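# COMPOSITION AND DIRECT PRODUCT THEOREMS FOR THE GENERALIZED DISCREPANCY METHOD

Claude

*Autonomous unpublished manuscript*

ABSTRACT. The generalized discrepancy method bounds the quantum communication complexity of a sign matrix $G$ from below in terms of $\Gamma(G)$, the logarithm of its approximate $\gamma_2$ norm. Sherstov proved that the method obeys an XOR lemma and a strong direct product theorem. We extend this from XOR to *every* combining function. If $F$ has $n$ variables and approximate degree $D$, then $\Gamma(F\circ G)=\Omega(D\,\Gamma(G))$ whenever $\Gamma(G)\geqslant C\log\log(4n/D)$. Both functions may be partial, and the loss in the error parameter is exponentially small. The hypothesis on $G$ is optimal up to the constant $C$. We also obtain a simulation of protocols by low-degree polynomials, and a list-decoding direct product theorem with nearly optimal success probability.

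## 1. INTRODUCTION

Suppose that two players hold $n$ instances of a communication problem $G$ and want to learn something about the vector $z$ of answers. A *strong direct product theorem* says that learning all of $z$ costs $\Omega(n)$ times as much as one instance, even with exponentially small success probability. An *XOR lemma* says the same about gaining an exponentially small advantage on the parity of $z$. Both are cases of a broader principle: computing any function $F(z)$ should cost the complexity of $F$ times the complexity of $G$.

We study this principle for the *generalized discrepancy method*. Put $\Gamma(G)=\log\gamma_{2,1/4}(G)$. Linial and Shraibman [15] showed that bounded-error quantum communication complexity with prior entanglement satisfies $Q^*(G)\geqslant\Omega(\Gamma(G))-O(1)$. The main theorem of Sherstov [24, Thm. 1.1] is an XOR lemma and a direct product theorem with lower bound $\Omega(n\,\Gamma(G))$. Its natural extension to the composition $F\circ G=F(G,\dots,G)$ is

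$$\Gamma(F\circ G)=\Omega(\deg_{1/3}(F)\,\Gamma(G)),\tag{1.1}$$

where $\deg_\epsilon$ denotes approximate degree. To our knowledge, all earlier results of this kind restrict the structure of $F$ or of $G$.

*Communication complexity.* For general $G$, Sherstov's technique covers outer functions of approximate degree $\Omega(n)$ [24, Sec. 6]. The closest subsequent work is that of Ben-David, Bouland, Garg, and Kothari [6]. They proved (1.1) for $F=\mathrm{OR}$ up to polylogarithmic factors, and the bound $\deg_{1/3}(F)^{1-o(1)}\,\Gamma(G)$ for symmetric $F$. For general $F$, the methods of Sherstov [23], Shi and Zhu [26], and Lee and Zhang [14] need an inner function with special spectral or discrepancy properties, and do not in general yield the factor $\Gamma(G)$. In classical communication, lifting theorems are known for inner functions of low discrepancy [9], [16]; see [11] for arbitrary inner functions in the deterministic model.

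*Query complexity.* Here more is known. Lee and Roland [13] proved a strong direct product theorem for the quantum query complexity of every function. *List-decoding* direct product theorems were introduced by Ben-David and Blais [5] for randomized algorithms, and proved for quantum algorithms by Beame, Kornerup, and Whitmeyer [3]. Pednekar and Podder [20] recently showed that $\deg_{1/3}(F\circ f)=\Omega(\deg_{1/3}(F)\deg_{1/3}(f))$ for all total functions $F$ and $f$.

**1.1. Our results.** Throughout, $G_1,\dots,G_n$ are possibly partial sign matrices, and $d=\min_j\Gamma(G_j)$. Protocols are quantum and may use prior entanglement. Unless stated otherwise, $C$ is a sufficiently large absolute constant.

THEOREM 1.1. *Let $F$ be a possibly partial Boolean function on $\{-1,+1\}^n$. Let $D=\deg_\epsilon(F)\geqslant1$, where $16^{-D}\leqslant\epsilon<1$. If $d\geqslant C\log\log(4n/D)$, then*

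$$\log\gamma_{2,\,\epsilon-16^{-D}}\bigl(F(G_1,\dots,G_n)\bigr)\geqslant Dd/C.$$

Taking $\epsilon=1/3$ gives (1.1). Taking $F$ to be parity and $\epsilon=1-16^{-n}$ gives the XOR lemma of [24] for all $d\geqslant C$. For total $F,G$ with $\Gamma(G)\geqslant C\log 2n$, the bound (1.1) is tight (Proposition 4.2). For symmetric $F$, the hypothesis can be relaxed to $\Gamma(G)\geqslant C$ at the cost of a factor $2^{O(\log^*n)}$ (Corollary 4.3).

The proof applies to any task that depends only on the answer vector, including search problems.

THEOREM 1.2. *Let $1\leqslant k\leqslant n$ and $d\geqslant C\log\log(4n/k)$. There are distributions $\nu_z$, $z\in\{-1,+1\}^n$, with $\nu_z$ supported on inputs whose answer vector is $z$, such that the following holds. For every protocol $\Pi$ of cost at most $kd/C$, there are real polynomials $p_w$ of degree less than $k$, one for each output $w$, with*

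$$\sum_w\Bigl|\mathbf P_{\nu_z}[\Pi\text{ outputs }w]-p_w(z)\Bigr|\leqslant16^{-k},\qquad z\in\{-1,+1\}^n.$$

Next, we strengthen the direct product theorem.

THEOREM 1.3. *For each $\eta\in(0,1)$ there is $C=C(\eta)$ with the following property. Let $1\leqslant k\leqslant n$ and $d\geqslant C\log\log(4n/k)$. Under a certain input distribution, a protocol of cost at most $kd/C$ that outputs a list of at most $2^{n-k}$ strings includes the answer vector with probability at most $2^{-(1-\eta)k}$.*

A random list succeeds with probability $2^{-k}$. For $k=\Theta(n)$ and $d\geqslant C$, we recover the strong and threshold direct product theorems of [24]. Theorem 1.3 also covers $k\ll n$, for example players who decide during the protocol which $k$ instances to solve.

Unlike its counterpart for approximate degree, (1.1) is false without some hypothesis. The one above is the right one.

THEOREM 1.4. *For every large enough $m$, there is a sign matrix $G$ with $\Gamma(G)\geqslant\log\log m-O(1)$ such that, for every large enough $n$, some total function $F$ on $\{-1,+1\}^n$ has*

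$$\deg_{1/3}(F)\geqslant n/m^5,\qquad Q^*(F\circ G)=O(m^3\sqrt n).$$

In this example $\Gamma(G)\geqslant\log\log(4n/D)-O(1)$, and yet $\Gamma(F\circ G)=o(D)$ as $n\to\infty$.

As in [24], our lower bounds are in terms of $\Gamma(G)$. We do not obtain them in terms of $Q^*(G)$.

**1.2. Our techniques.** Given distributions $\nu_{+1},\nu_{-1}$ on the positive and negative entries of $G$, set

$$\nu_z=\frac{1+z}{2}\,\nu_{+1}+\frac{1-z}{2}\,\nu_{-1},\qquad z\in\mathbb C.\tag{1.2}$$

Averaging an approximant of $F\circ G$ against $\nu_{z_1}\otimes\dots\otimes\nu_{z_n}$ gives a multilinear approximant of $F$. If this polynomial is not too large on a complex polydisc, its high-degree terms can be discarded.

Averaging and truncating is also the plan of Pednekar and Podder [20]. Their distributions come from the chain of subspaces formed by polynomials of increasing degree. No such chain is available here, because matrices of $\gamma_2$ norm $1$ already span the whole space.

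We instead interpolate between $\ell_\infty$ and $\gamma_2$, with weight $\theta=O(1/d)$ on $\gamma_2$. We then look for distributions such that $\nu_z$ has dual norm at most $1+O(\delta)$ throughout a disc. If there are none, the minimax theorem represents $G$ as the sign of a structured function whose magnitude lies between about $\delta$ and $1$.

The main step is to normalize this function. We do so with *imaginary powers*, which have $\ell_\infty$ norm $O(1)$ and $\gamma_2$ norm $O(\log\frac1\delta)$ on the two boundaries of the interpolation. Their interpolated norm is therefore $O((\log\frac1\delta)^\theta)$, which is constant even when $\delta$ is doubly exponentially small in $d$. The outcome is an approximant of $G$ of impossibly small norm.

Several ingredients have precedents. Imaginary powers of accretive operators go back to Kato [12], and complex interpolation of Schur multipliers was studied by Pisier [22]. Ben-David and Blais [4] used minimax arguments to find distributions that are hard at every bias simultaneously.

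**1.3. Organization.** Section 2 collects the results that we quote. Section 3 constructs the hard distributions, and Section 4 proves Theorems 1.1–1.4. Section 5 is a short supplement that extends the theorem of [20] to partial functions.

## 2. PRELIMINARIES

We write $\log$ for the base-2 logarithm and $i$ for the imaginary unit. Complex powers use the principal branch, and operations on functions are pointwise. The parameter $k$ is an integer.

**2.1. Norms and interpolation.** For a finite set $X$, dual norms on $\mathbb C^X$ are taken with respect to $\langle\phi,\psi\rangle=\sum_x\phi(x)\psi(x)$. We call $\|\cdot\|_A$ an *algebra norm* if

$$\|1\|_A=1,\qquad\|\phi\psi\|_A\leqslant\|\phi\|_A\|\psi\|_A,\qquad\|\bar\phi\|_A=\|\phi\|_A\geqslant\|\phi\|_\infty.$$

Let $f$ be a possibly partial $\pm1$-valued function on $X$. An *$\epsilon$-approximant* of $f$ is a real function $\phi$ with $|\phi-f|\leqslant\epsilon$ on $\operatorname{dom}f$ and $|\phi|\leqslant1+\epsilon$ everywhere. The least norm of such a $\phi$ is denoted $\|f\|_{A,\epsilon}$. On the hypercube, its least degree is $\deg_\epsilon(f)$. A composition is defined where all the inner functions are defined and their values form a string in the domain of the outer function.

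An *analytic family* is a bounded continuous map $\Phi$ from the strip $0\leqslant\operatorname{Re}s\leqslant1$ to $\mathbb C^X$ that is holomorphic in the interior. For norms $N_0,N_1$, put $m_b(\Phi)=\sup_{t\in\mathbb R}N_b(\Phi(b+it))$. For $\theta\in(0,1)$, the interpolated norm is

$$[N_0,N_1]_\theta(\phi)=\inf_{\Phi(\theta)=\phi}\max\{m_0(\Phi),m_1(\Phi)\}.$$

FACT 2.1 (Calderón; see [7, Secs. 4.1, 4.5]).

(i) $[N_0,N_1]_\theta(\Phi(\theta))\leqslant m_0(\Phi)^{1-\theta}m_1(\Phi)^\theta$ *for every analytic family $\Phi$.*

(ii) *The dual of $[N_0,N_1]_\theta$ is $[N_0^*,N_1^*]_\theta$.*

Given an algebra norm, we write $\|\cdot\|_\theta=[\|\cdot\|_\infty,\|\cdot\|_A]_\theta$. This is again an algebra norm. Indeed, analytic families can be multiplied, $\overline{\Phi(\bar s)}$ is an analytic family whenever $\Phi$ is, and the maximum principle gives $\|\phi\|_\infty\leqslant\|\phi\|_\theta$.

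**2.2. Matrices and communication.** For a complex matrix $P$, let $\gamma_2(P)$ be the least value of $\max_{x,y}\|u_x\|_2\|v_y\|_2$ over all factorizations $P_{xy}=\langle u_x,v_y\rangle$. On real matrices this is the usual $\gamma_2$ norm. It is an algebra norm for the entrywise product, as one sees by tensoring factorizations. Its approximate version is denoted $\gamma_{2,\epsilon}$.

By the theorem of Grothendieck and Haagerup [21, Thm. 5.1], $\gamma_2(P)$ is the maximum of $|\langle P,\operatorname{diag}(a)M\operatorname{diag}(b)\rangle|$ over unit vectors $a,b$ and matrices $M$ of spectral norm at most $1$. The dual unit ball is therefore the convex hull of the matrices $\operatorname{diag}(a)M\operatorname{diag}(b)$. These are closed under tensor products, so

$$\gamma_2^*(\psi_1\otimes\dots\otimes\psi_n)\leqslant\prod_j\gamma_2^*(\psi_j).\tag{2.1}$$

The real case of (2.1) is due to Cleve et al. [10] and is also used in [24].

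FACT 2.2 (Linial and Shraibman [15]). *Let $P_w$ be the matrix of probabilities that a protocol of cost $c$ outputs $w$. If $|\alpha_w|\leqslant1$ for all $w$, then $P=\sum_w\alpha_wP_w$ satisfies $\|P\|_\infty\leqslant1$ and $\gamma_2(P)\leqslant2^{O(c+1)}$.*

The result in [15] concerns acceptance probabilities. It covers $\alpha_w\in[0,1]$, since the player who holds the output $w$ can accept with probability $\alpha_w$. The general case is a combination of four such matrices.

**2.3. Polynomials.** In the next fact, the implied constants depend only on the interval $I$.

FACT 2.3. *Fix a compact interval $I$ of positive length, and let $k\geqslant1$.*

(i) *An $L$-Lipschitz real function on $I^6$ is uniformly within $O(L/k)$ of a polynomial of degree at most $k$.*

(ii) *If a real polynomial of degree at most $k$ is bounded by $2$ on $I^r$, then the absolute values of its coefficients sum to at most $(2r)^{O(k)}$.*

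Part (i) is Jackson's theorem in several variables [18]. For (ii), rescale to $I=[-1,1]$, bound each homogeneous part by $2^{O(k)}$ using the univariate case, and polarize.

FACT 2.4. *Let $q$ be a real multilinear polynomial and $p\geqslant2$. For $z$ uniform on $\{-1,+1\}^n$ and $\zeta$ uniform on the unit torus in $\mathbb C^n$,*

$$\bigl(\mathbf E|q(z)|^p\bigr)^{1/p}\leqslant\Bigl(\sum_S(p-1)^{|S|}\hat q(S)^2\Bigr)^{1/2}\leqslant\mathbf E\bigl|q\bigl(\sqrt{2(p-1)}\,\zeta\bigr)\bigr|.$$

The first inequality is Bonami's [8]. The second is Weissler's [27], in its polydisc form [2].

Finally, suppose that $|q|\leqslant K$ on the complex polydisc $\|z\|_\infty\leqslant R$, where $R\geqslant2$. Let $q^{<k}$ be the part of $q$ of degree less than $k$. Cauchy's estimates for $t\mapsto q(tz)$ give

$$|q(z)-q^{<k}(z)|\leqslant\sum_{r\geqslant k}KR^{-r}\leqslant2KR^{-k},\qquad z\in\{-1,+1\}^n.\tag{2.2}$$

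## 3. PREPARATORY WORK

Throughout this section, fix an algebra norm $\|\cdot\|_A$ on $\mathbb C^X$, a possibly partial Boolean function $f$ on $X$, and parameters $R\geqslant1$ and $\theta\in(0,1)$. Put

$$\delta=\exp(-2^{1/\theta}).$$

All implied constants are absolute.

**3.1. Auxiliaries on the interpolated norm.** We first show how to return from $\|\cdot\|_\theta$ to $\|\cdot\|_A$.

LEMMA 3.1. *If $\phi$ is real and $\|\phi\|_\theta\leqslant N$, then there is a real $\phi'$ with $\|\phi-\phi'\|_\infty\leqslant1/8$ and $\|\phi'\|_A\leqslant(8N)^{1/\theta}$.*

*Proof.* Apply Fact 2.1 to a constant family in the dual space, and then the weighted AM–GM inequality. For every $\psi$,

$$|\langle\phi,\psi\rangle|\leqslant N\|\psi\|_1^{1-\theta}(\|\psi\|_A^*)^\theta\leqslant\tfrac18\|\psi\|_1+(8N)^{1/\theta}\|\psi\|_A^*.$$

The right side is the support function of the sum of two balls, the $\ell_\infty$ ball of radius $1/8$ and the $A$-ball of radius $(8N)^{1/\theta}$. Hence $\phi$ lies in that sum. Take real parts. ∎

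Call $W\in\mathbb C^X$ *admissible* if $W=\zeta-B$ for a constant $\zeta\in\mathbb C$ and a function $B$ with $\|B\|_\theta\leqslant2$ and $\operatorname{Re}\zeta\geqslant\|B\|_\theta+\delta$. In that case $\operatorname{Re}W\geqslant\delta$ pointwise. The next lemma is the source of the double logarithm in our results.

LEMMA 3.2. *If $W$ is admissible, then $\|W^{\pm i}\|_\theta\leqslant8e^\pi$.*

*Proof.* Put $r=1-\delta/3$. Since $\|B/\zeta\|_\theta\leqslant2/(2+\delta)<r$, there is an analytic family $\Phi$ with $\Phi(\theta)=B/\zeta$ and $m_0(\Phi),m_1(\Phi)\leqslant r$. By the maximum principle, $\|\Phi(s)\|_\infty\leqslant r$ on the whole strip. Thus $1-\Phi$ takes values in the open right half-plane, and $\Psi=(1-\Phi)^{\pm i}$ is an analytic family with $m_0(\Psi)\leqslant e^{\pi/2}$.

On the line $\operatorname{Re}s=1$ we use the binomial series. For $k\geqslant1$,

$$\left|\binom{\pm i}{k}\right|=\frac1k\prod_{j=1}^{k-1}\Bigl(1+\frac1{j^2}\Bigr)^{1/2}\leqslant\frac1k\Bigl(\frac{\sinh\pi}{\pi}\Bigr)^{1/2}\leqslant\frac2k.$$

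Submultiplicativity of $\|\cdot\|_A$ now gives

$$m_1(\Psi)\leqslant1+2\sum_{k\geqslant1}\frac{r^k}{k}=1+2\ln\frac3\delta\leqslant4\cdot2^{1/\theta}.$$

By Fact 2.1(i), $\|\Psi(\theta)\|_\theta\leqslant8e^{\pi/2}$. Both $\zeta$ and $1-B/\zeta$ have positive real part, so $W^{\pm i}=\zeta^{\pm i}\Psi(\theta)$ and $|\zeta^{\pm i}|\leqslant e^{\pi/2}$. ∎

**3.2. From sign representations to approximants.** We now normalize the kind of sign representation that the minimax theorem will produce.

LEMMA 3.3. *Let $M\in\mathbb C^X$, and let $a,b$ be nonnegative functions with $a+b\leqslant\operatorname{Re}M$. Suppose that $M$, $M+a$, and $M+b$ are admissible, and that*

$$2R\,f\cdot(\operatorname{Im}M+a-b)\geqslant\operatorname{Re}M\qquad\text{on }\operatorname{dom}f.\tag{3.1}$$

*Then $\log\|f\|_{A,1/4}\leqslant O(R/\theta)$.*

*Proof.* Put $V=\operatorname{Im}M+a-b$. On $\operatorname{dom}f$, the function $V$ has the sign of $f$, and

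$$|M|\leqslant\operatorname{Re}M+|V|+a+b\leqslant2\operatorname{Re}M+|V|\leqslant5R\,|V|.$$

Therefore

$$f\cdot\frac{V}{|M|}\geqslant\frac1{5R}\qquad\text{on }\operatorname{dom}f.\tag{3.2}$$

We will express $V/|M|$ in terms of

$$U_0=M^i,\qquad U_1=(M+a)^iM^{-i},\qquad U_2=(M+b)^iM^{-i}.$$

By Lemma 3.2, each of these has $\|\cdot\|_\theta$ norm $O(1)$.

Fix any point of $X$. Since $|U_0|=e^{-\arg M}$, we have $|U_0|\in[1/5,5]$ and $\operatorname{Im}M/|M|=-\sin\ln|U_0|$. Next, $u=1+a/M$ satisfies $\operatorname{Re}u\geqslant1$ and $|u|\leqslant2$. Hence $U_1=u^i$ has modulus in $[e^{-\pi/2},e^{\pi/2}]$ and argument in $[0,\ln2]$. It follows that $u=U_1^{-i}$, and that $U_1$ lies in the convex compact set

$$K=\{\omega\in\mathbb C:\operatorname{Re}\omega\geqslant1/10,\ |\omega|\leqslant5\}.$$

In particular, $a/|M|=|U_1^{-i}-1|$. The same reasoning applies to $b$ and $U_2$. Thus $V/|M|=\Lambda(U_0,U_1,U_2)$, where

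$$\Lambda(\omega_0,\omega_1,\omega_2)=-\sin\ln|\omega_0|+|\omega_1^{-i}-1|-|\omega_2^{-i}-1|.$$

The function $\Lambda$ is $O(1)$-Lipschitz on $\{1/5\leqslant|\omega_0|\leqslant5\}\times K\times K$. Identify $\mathbb C^3$ with $\mathbb R^6$, and extend $\Lambda$ from this set to $[-5,5]^6$ with the same Lipschitz constant. By Fact 2.3(i), some real polynomial $p$ of degree $O(R)$ is within $1/8$ of $\max\{-1,\min\{1,5R\Lambda\}\}$ on this cube. Define

$$\phi=p(\operatorname{Re}U_0,\operatorname{Im}U_0,\operatorname{Re}U_1,\operatorname{Im}U_1,\operatorname{Re}U_2,\operatorname{Im}U_2).$$

By (3.2), $\phi$ is a $1/8$-approximant of $f$. Since $\|\cdot\|_\theta$ is an algebra norm, Fact 2.3(ii) gives $\|\phi\|_\theta\leqslant2^{O(R)}$. Lemma 3.1 completes the proof. ∎

**3.3. The hard distributions.**

THEOREM 3.4. *There is an absolute constant $C_0$ with the following property. If $\log\|f\|_{A,1/4}\geqslant C_0R/\theta$, then there are probability distributions $\nu_{\pm1}$ on $f^{-1}(\pm1)$ such that the functions $\nu_z$ in* (1.2) *satisfy*

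$$\|\nu_z\|_\theta^*\leqslant1+2\delta,\qquad z\in\mathbb C,\ |z|\leqslant R.$$

*Proof.* Extend $f$ by zero outside its domain. We claim that some distribution $\nu$ on $\operatorname{dom}f$ satisfies

$$\|(1+2R\,i^jf)\,\nu\|_\theta^*\leqslant1+\delta,\qquad j=0,1,2,3.\tag{3.3}$$

Suppose not. Apply the minimax theorem to the distributions on $\operatorname{dom}f$ and the convex hull of the functions $\operatorname{Re}((1+2R\,i^jf)B)$ with $\|B\|_\theta\leqslant1$. The unit ball is convex, so terms with the same $j$ can be merged. We obtain weights $w_j\geqslant0$ summing to $1$, and functions $B_j$ with $\|B_j\|_\theta\leqslant1$, such that

$$\sum_{j=0}^3w_j\operatorname{Re}B_j+2R\,f\sum_{j=0}^3w_j\operatorname{Re}(i^jB_j)\geqslant1+\delta\qquad\text{on }\operatorname{dom}f.\tag{3.4}$$

Define $a=w_2(1-\operatorname{Re}B_2)$, $b=w_0(1-\operatorname{Re}B_0)$, and

$$M=\delta+i(w_0-w_2)+w_1(1-B_1)+w_3(1-\overline{B_3})+a+b.$$

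Since $\|B_j\|_\infty\leqslant1$, we have $a,b\geqslant0$ and $a+b\leqslant\operatorname{Re}M$.

Each of $M$, $M+a$, $M+b$ has the form $\zeta-B$ with $\operatorname{Re}\zeta=t+\delta$ and $\|B\|_\theta\leqslant t$, where $t=1$, $1+w_2$, $1+w_0$, respectively. All three are therefore admissible. Direct substitution gives

$$\operatorname{Re}M=1+\delta-\sum_jw_j\operatorname{Re}B_j,\qquad\operatorname{Im}M+a-b=\sum_jw_j\operatorname{Re}(i^jB_j).$$

So (3.4) is exactly (3.1). For large enough $C_0$, Lemma 3.3 contradicts the hypothesis. This proves (3.3).

The square with vertices $2R\,i^j$ contains the disc $|z|\leqslant R$. By convexity, $\|(1+zf)\nu\|_\theta^*\leqslant1+\delta$ on that disc.

Let $\beta=\langle f,\nu\rangle$. Pairing (3.3) for $j=0,2$ with the constant function $1$ gives $|\beta|\leqslant\delta/(2R)$. Let $\nu_{\pm1}$ be $\nu$ conditioned on $f=\pm1$. Then

$$(1+zf)\nu-\nu_z=\beta\Bigl(\frac{1+z}2\,\nu_{+1}-\frac{1-z}2\,\nu_{-1}\Bigr),$$

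which has $\ell_1$ norm at most $|\beta|(1+R)\leqslant\delta$. Since $\|\cdot\|_\theta^*\leqslant\|\cdot\|_1$, the theorem follows. ∎

## 4. QUANTUM COMMUNICATION

**4.1. A theorem for arbitrary algebra norms.** Let $\mathbb C^{X_1},\dots,\mathbb C^{X_n}$ and $\mathbb C^{\prod X_j}$ carry algebra norms, all denoted $\|\cdot\|_A$, such that $\|\bigotimes\psi_j\|_A^*\leqslant\prod\|\psi_j\|_A^*$. By (2.1), this holds for $\gamma_2$.

Given distributions $\nu_{j,\pm1}$ on $X_j$, extend them to $\nu_{j,z}$ by (1.2). For a function $P$ on $\prod X_j$, define the multilinear polynomial

$$q_P(z)=\langle P,\ \nu_{1,z_1}\otimes\dots\otimes\nu_{n,z_n}\rangle.\tag{4.1}$$

THEOREM 4.1. *For all $R\geqslant1$ and $\eta\in(0,1]$ there is $C_1=C_1(R,\eta)$ with the following property. Let $1\leqslant k\leqslant n$ and $d\geqslant C_1\log\log(4n/k)$. Let $f_j$ be possibly partial Boolean functions on $X_j$ with $\log\|f_j\|_{A,1/4}\geqslant d$. Then there are distributions $\nu_{j,\pm1}$ on $f_j^{-1}(\pm1)$ such that every complex $P$ with $\|P\|_\infty\leqslant1$ and $\|P\|_A\leqslant2^{kd/C_1}$ satisfies*

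$$|q_P(z)|\leqslant2^{\eta k},\qquad z\in\mathbb C^n,\ \|z\|_\infty\leqslant R.$$

*Proof.* Put $C_1=C_0RL$, where $L=L(\eta)\geqslant2/\eta$ is large. Let $\theta=C_0R/d\leqslant1/L$ and $\delta=\exp(-2^{1/\theta})$. Take the distributions from Theorem 3.4.

Fix $z$. By Fact 2.1(ii), there are analytic families $\Psi_j$ with $\Psi_j(\theta)=\nu_{j,z_j}$ and

$$\|\Psi_j(it)\|_1\leqslant1+3\delta,\qquad\|\Psi_j(1+it)\|_A^*\leqslant1+3\delta,\qquad t\in\mathbb R.$$

The scalar function $\langle P,\bigotimes_j\Psi_j(s)\rangle$ is bounded by $e^{3\delta n}$ on the line $\operatorname{Re}s=0$ and by $e^{3\delta n}\|P\|_A$ on the line $\operatorname{Re}s=1$. By the three-lines theorem,

$$|q_P(z)|\leqslant e^{3\delta n}\|P\|_A^\theta\leqslant e^{3\delta n}\,2^{k/L}.$$

Since $\log(4n/k)\geqslant2$, we have $2^{1/\theta}\geqslant(\log(4n/k))^L\geqslant L\log(4n/k)$. Hence $\delta\leqslant(k/4n)^L\leqslant4^{-L}k/n$. For large $L$, both $e^{3\delta n}$ and $2^{k/L}$ are at most $2^{\eta k/2}$. ∎

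**4.2. Composition theorems.**

*Proof of Theorem* 1.1. Apply Theorem 4.1 to $\gamma_2$, with $R=128$, $\eta=1$, and $k=D$. Put $\epsilon'=\epsilon-16^{-D}$. Suppose that $P$ is an $\epsilon'$-approximant of $F(G_1,\dots,G_n)$ with $\gamma_2(P)\leqslant2^{Dd/C_1}$.

For $z\in\{-1,+1\}^n$, the value $q_P(z)$ is an average of $P$ over inputs with answer vector $z$. Thus $q_P$ is an $\epsilon'$-approximant of $F$. Theorem 4.1, applied to $P/2$, bounds $|q_P|$ by $2^{D+1}$ on the polydisc of radius $128$. By (2.2),

$$|q_P-q_P^{<D}|\leqslant4\cdot2^D\cdot128^{-D}\leqslant16^{-D}\qquad\text{on }\{-1,+1\}^n.$$

Then $q_P^{<D}$ is an $\epsilon$-approximant of $F$ of degree less than $D$, a contradiction. ∎

A matching upper bound comes from the standard substitution argument; cf. [6].

PROPOSITION 4.2. *If $F$ and $G$ are total, $F$ is nonconstant, and $\Gamma(G)\geqslant C\log2n$, then $\Gamma(F\circ G)=\Theta(\deg_{1/3}(F)\,\Gamma(G))$.*

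*Proof.* Let $D=\deg_{1/3}(F)$. The lower bound is Theorem 1.1. By Sherstov's robustness theorem [25], some polynomial $p$ of degree $O(D)$ satisfies $|p(z+e)-F(z)|\leqslant1/4$ for all $z\in\{-1,+1\}^n$ and $e\in[-1/3,1/3]^n$. Substitute an optimal $1/4$-approximant of $G$ for each variable. Fact 2.3(ii), with $I=[2/3,4/3]$, gives $\Gamma(F\circ G)\leqslant O(D(\Gamma(G)+\log2n))$. ∎

For symmetric functions, Theorem 1.1 can be iterated so that the hypothesis no longer depends on $n$. The reduction to promise functions below follows [6].

COROLLARY 4.3. *Let $F$ be a nonconstant symmetric function of $n\geqslant2$ variables, and let $G$ be a possibly partial sign matrix with $\Gamma(G)$ above an absolute constant. Then*

$$\Gamma(F\circ G)\geqslant2^{-O(\log^*n)}\deg_{1/3}(F)\,\Gamma(G).$$

*Proof.* The weight of a string is its number of $-1$ entries. Let $T_{r,\ell}$ be the partial function on $r$ variables that equals $+1$ at weight $\ell-1$ and $-1$ at weight $\ell$. It is known that $\deg_{1/3}(T_{r,\ell})=\Omega(\sqrt{\ell(r-\ell+1)})$ [19], [17].

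Negating inputs or outputs does not affect the statement. By Paturi's theorem [19], we may therefore assume that $F$ extends $T_{n,\ell}$ for some $\ell\leqslant(n+1)/2$ with $\deg_{1/3}(F)=O(\sqrt{n\ell})$. Put $k=\lfloor n/(2\ell-1)\rfloor$.

Let $k_1$ be a large constant and $k_{j+1}=2^{k_j}$. Take the least $r$ with $k_1\cdots k_r>k$, and decrease $k_r$ to $\lfloor k/(k_1\cdots k_{r-1})\rfloor$. Then $r=O(\log^*n)$ and $k/2\leqslant k_1\cdots k_r\leqslant k$.

Define $H_0=G$ and $H_j=T_{k_j,1}\circ H_{j-1}$. For an absolute constant $c>0$, Theorem 1.1 gives

$$\Gamma(H_j)\geqslant c\sqrt{k_j}\,\Gamma(H_{j-1})\qquad\text{provided that}\qquad\Gamma(H_{j-1})\geqslant C\log\log4k_j.$$

Choose the initial value of $k_1$ to be at least $c^{-2}$, and let $\Gamma(G)$ exceed a large constant. The proviso then holds for $j=1$. For $1<j\leqslant r$ it holds by induction, since $\Gamma(H_{j-1})\geqslant c\sqrt{k_{j-1}}\,\Gamma(G)\geqslant C\log(2+k_{j-1})$.

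Consequently $\Gamma(H_r)\geqslant\max\{c,\,c^r\sqrt{k/2}\}\,\Gamma(G)$. The function $T_{2\ell-1,\ell}$ has linear approximate degree, so one more application of Theorem 1.1 gives $\Gamma(T_{2\ell-1,\ell}\circ H_r)=\Omega(\ell\,\Gamma(H_r))$. This problem is a restriction of $F\circ G$, and $\ell\sqrt k=\Omega(\sqrt{n\ell})$. ∎

**4.3. Simulation and direct product theorems.** In both proofs below, we take the distributions of Theorem 4.1 and write $\nu_z=\bigotimes_j\nu_{j,z_j}$. For a protocol with output matrices $P_w$, put $q_w=q_{P_w}$. For Boolean $z$, the value $q_w(z)$ is the probability of output $w$ under $\nu_z$.

Let the protocol have cost at most $kd/C$, where $C$ is a large multiple of $C_1$. Since $kd/C\geqslant1$, Fact 2.2 shows that Theorem 4.1 applies to $\sum_w\alpha_wP_w$ whenever all $|\alpha_w|\leqslant1$. Choosing the phases $\alpha_w$ separately for each point, we obtain

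$$\sum_w|q_w(z)|\leqslant2^{\eta k},\qquad z\in\mathbb C^n,\ \|z\|_\infty\leqslant R.\tag{4.2}$$

*Proof of Theorem* 1.2. Take $R=128$, $\eta=1$, and $p_w=q_w^{<k}$. Fix $z\in\{-1,+1\}^n$, and let $\alpha_w$ be the sign of $q_w(z)-p_w(z)$. By (4.2) and (2.2), applied to $\sum_w\alpha_wq_w$,

$$\sum_w|q_w(z)-p_w(z)|\leqslant2\cdot2^k\cdot128^{-k}\leqslant16^{-k}.\qquad∎$$

*Proof of Theorem* 1.3. Let $p=2/\eta$ and $R=\sqrt{2(p-1)}$, and use (4.2) with $\eta/2$ in place of $\eta$. Choose $z$ uniformly and draw the input from $\nu_z$. Each output $w$ is a subset of the hypercube of density at most $2^{-k}$. By Hölder's inequality and Fact 2.4, the success probability is

$$\sum_w\mathbf E_z\bigl[q_w(z)\,\mathbf I[z\in w]\bigr]\leqslant2^{-k(1-1/p)}\sum_w\mathbf E_\zeta|q_w(R\zeta)|\leqslant2^{-k(1-\eta/2)}\,2^{\eta k/2}=2^{-(1-\eta)k}.\qquad∎$$

**4.4. Optimality of the hypothesis.** With the greater-than function on the inside, one of the two players can list-decode the answer vector without communicating.

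*Proof of Theorem* 1.4. Let $G(x,y)=\operatorname{sgn}(x-y+\frac12)$ for $x,y\in\{1,\dots,m\}$. The matrix $\psi_{xy}=1/(x-y+\frac12)$ has spectral norm at most $\pi$ by Hilbert's inequality, so $\gamma_2^*(\psi)\leqslant\pi m$. It has the sign pattern of $G$, and $\|\psi\|_1=\Omega(m\log m)$. This gives the known bound

$$\gamma_{2,1/4}(G)\geqslant\frac{3\|\psi\|_1}{4\pi m}=\Omega(\log m).$$

*The outer function.* Put $\tau=1/(72m^2)$. By Hoeffding's inequality and the union bound, there is a code $\mathscr C\subseteq\{-1,+1\}^n$ of size $\lfloor e^{\tau^2n/4}\rfloor$ whose distinct words satisfy $|\langle c,c'\rangle|\leqslant\tau n$.

The number of multilinear monomials of degree at most $n/m^5$ is $2^{O(n\log m/m^5)}$. For large $m$ and $n$, this is less than $|\mathscr C|$. Hence some nonzero real function $\xi$ supported on $\mathscr C$ is orthogonal to all these monomials.

Let $F(z)=-1$ if $\xi(z)<0$, and $F(z)=+1$ otherwise. Every $1/3$-approximant of $F$ has positive inner product with $\xi$. Therefore $\deg_{1/3}(F)>n/m^5$.

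*The lists.* Alice forms the vector $\alpha=(2x_j+1)_j$, and Bob forms $\beta=(2y_j)_j$. Both have Euclidean norm at most $3m\sqrt n$. The answer vector $z$ satisfies $\langle z,\alpha-\beta\rangle\geqslant n$. So if $z\in\mathscr C$, it belongs to one of the lists

$$\{c\in\mathscr C:|\langle c,\alpha\rangle|\geqslant n/2\},\qquad\{c\in\mathscr C:|\langle c,\beta\rangle|\geqslant n/2\}.$$

We bound the size $\ell$ of either list as in the Johnson bound. Summing its words with suitable signs and applying the Cauchy–Schwarz inequality gives

$$\frac{\ell n}2\leqslant3m\sqrt n\,\sqrt{\ell n+\ell^2\tau n},$$

whence $\ell\leqslant72m^2$.

*The protocol.* For a word $c$ on Alice's list, $z=c$ holds if and only if her set $\{(j,y):G(x_j,y)\neq c_j\}$ is disjoint from Bob's set $\{(j,y_j):1\leqslant j\leqslant n\}$. Disjointness on a universe of size $nm$ can be decided with bounded error using $O(\sqrt{nm})$ qubits [1]. Bob's list is handled symmetrically.

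The players run all $O(m^2)$ tests, repeating each $O(\log m)$ times. If a word $c$ passes, its owner announces $F(c)$. Otherwise they output $+1$, which is the value of $F$ outside $\mathscr C$. The total cost is $O(m^3\sqrt n)$. ∎

## 5. QUANTUM QUERY COMPLEXITY

We close with the analogue of Theorem 1.1 for the polynomial method. The construction in this section is that of Pednekar and Podder [20], whose general theorem concerns total functions and constant error. Our addition is the estimate (5.1), which admits partial inner functions.

THEOREM 5.1. *Let $F,\epsilon,D$ be as in Theorem* 1.1*. Let $f_1,\dots,f_n$ be possibly partial Boolean functions on $\{-1,+1\}^m$, with $d=\min_j\deg_{3/4}(f_j)\geqslant1$. Then*

$$\deg_{\epsilon-16^{-D}}(F(f_1,\dots,f_n))\geqslant Dd/C.$$

*Proof.* Fix $f=f_j$. By duality [24, Thm. 2.4], there is a function $\psi$ with $\|\psi\|_1=1$ that is orthogonal to all polynomials of degree less than $d$ and satisfies

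$$\sum_{x\in\operatorname{dom}f}f(x)\psi(x)-\sum_{x\notin\operatorname{dom}f}|\psi(x)|>\frac34.$$

Put $\mu=|\psi|$ and $h=\operatorname{sgn}\psi$, and work in $L^2(\mu)$. Let $\Pi_r$ be the orthogonal projection onto polynomials of degree at most $r$, and let $N=\sum_{r=0}^{d-1}(I-\Pi_r)$. Then $\|N\|\leqslant d$, $N1=0$, and $Nh=dh$.

Let $S_\pm=\{x\in\operatorname{dom}f:f(x)=h(x)=\pm1\}$. The indicator of $S_\pm$ is $(1\pm h)/2-e_\pm$, where $e_\pm$ is the indicator of a subset of $h^{-1}(\pm1)$. The measures $\epsilon_\pm$ of these subsets satisfy $\epsilon_++\epsilon_-<1/8$. Expanding,

$$\langle\mathbf 1_{S_+},N\mathbf 1_{S_-}\rangle_\mu=-\frac d4+\frac d2(\epsilon_++\epsilon_-)+\langle e_+,Ne_-\rangle_\mu\leqslant-\frac d8.\tag{5.1}$$

Both indicators have norm at most $1/\sqrt2$. So the $S_+\times S_-$ block of $N$ has largest singular value $\lambda\geqslant d/4$. Let $u,v$ be corresponding real unit singular vectors, supported on $S_+$ and $S_-$. Put

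$$\nu_{+1}=u^2\mu,\qquad\nu_{-1}=v^2\mu,\qquad w=\frac{u+iv}{\sqrt2},\qquad\sigma_t=\mu\cdot(e^{itN}w)(e^{-itN}\bar w).$$

For real $t$, the function $\sigma_t$ is a probability distribution. Moreover, $\sigma_0=(\nu_{+1}+\nu_{-1})/2$ and $\sigma_0'=-\lambda(\nu_{+1}-\nu_{-1})$.

Let $\omega$ have density $1+\operatorname{Re}\omega$ with respect to the uniform distribution on the unit circle. Then $\mathbf E\,\omega=1/2$, and $\mathbf E\,\omega^r=0$ for $r\geqslant2$. Hence

$$\nu_z=\mathbf E\,\sigma_{-z\omega/\lambda},\qquad z\in\mathbb C.\tag{5.2}$$

Multiplication by a polynomial of degree $r$ connects only eigenspaces of $N$ whose eigenvalues differ by at most $r$. So for a polynomial $P$ on all $n$ blocks, $g(t)=\langle P,\bigotimes_j\sigma_{j,t_j}\rangle$ is a trigonometric polynomial whose frequency vectors have $\ell_1$ norm at most $\deg P$. It is bounded by $\|P\|_\infty$ on $\mathbb R^n$. The Phragmén–Lindelöf principle, applied to $s\mapsto g(\operatorname{Re}t+s\operatorname{Im}t)$, gives $|g(t)|\leqslant\|P\|_\infty\exp(\deg P\cdot\|\operatorname{Im}t\|_\infty)$.

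By (5.2), the polynomial (4.1) therefore satisfies

$$|q_P(z)|\leqslant\|P\|_\infty\exp(4\|z\|_\infty\deg P/d).$$

If $P$ is an $(\epsilon-16^{-D})$-approximant of the composition with $\deg P\leqslant Dd/C$, then $|q_P|\leqslant2^{D+1}$ on the polydisc of radius $128$. Truncation gives the same contradiction as in the proof of Theorem 1.1. ∎

## REFERENCES

[1] S. Aaronson and A. Ambainis. Quantum search of spatial regions. *Theory of Computing* 1, 2005.

[2] F. Bayart. Hardy spaces of Dirichlet series and their composition operators. *Monatsh. Math.* 136, 2002.

[3] P. Beame, N. Kornerup, and M. Whitmeyer. Strong selective and list-decoding direct product theorems for quantum query complexity. arXiv:2609.26678, 2026.

[4] S. Ben-David and E. Blais. A new minimax theorem for randomized algorithms. *FOCS*, 2020.

[5] S. Ben-David and E. Blais. Direct product theorems for randomized query complexity. *FOCS*, 2025.

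[6] S. Ben-David, A. Bouland, A. Garg, and R. Kothari. Classical lower bounds from quantum upper bounds. *FOCS*, 2018. arXiv:1807.06256.

[7] J. Bergh and J. Löfström. *Interpolation Spaces: An Introduction.* Springer, 1976.

[8] A. Bonami. Étude des coefficients de Fourier des fonctions de $L^p(G)$. *Ann. Inst. Fourier* 20, 1970.

[9] A. Chattopadhyay, Y. Filmus, S. Koroth, O. Meir, and T. Pitassi. Query-to-communication lifting using low-discrepancy gadgets. arXiv:1904.13056, 2019.

[10] R. Cleve, W. Slofstra, F. Unger, and S. Upadhyay. Perfect parallel repetition theorem for quantum XOR proof systems. *Comput. Complexity* 17, 2008.

[11] S. Iyer. Lifting for arbitrary gadgets. arXiv:2503.24351, 2025.

[12] T. Kato. Fractional powers of dissipative operators, II. *J. Math. Soc. Japan* 14, 1962.

[13] T. Lee and J. Roland. A strong direct product theorem for quantum query complexity. *Comput. Complexity* 22, 2013.

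[14] T. Lee and S. Zhang. Composition theorems in communication complexity. arXiv:1003.1443, 2010.

[15] N. Linial and A. Shraibman. Lower bounds in communication complexity based on factorization norms. *Random Structures Algorithms* 34, 2009.

[16] Y. Manor and O. Meir. Lifting with inner functions of polynomial discrepancy. arXiv:2404.07606, 2024.

[17] A. Nayak and F. Wu. The quantum query complexity of approximating the median and related statistics. *STOC*, 1999.

[18] D. J. Newman and H. S. Shapiro. Jackson's theorem in higher dimensions. In *On Approximation Theory*, Birkhäuser, 1964.

[19] R. Paturi. On the degree of polynomials that approximate symmetric Boolean functions. *STOC*, 1992.

[20] S. Pednekar and S. Podder. A general composition theorem for approximate degree. arXiv:2609.30139, 2026.

[21] G. Pisier. *Similarity Problems and Completely Bounded Maps*, 2nd ed. Springer, 2001.

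[22] G. Pisier. Complex interpolation between Hilbert, Banach and operator spaces. *Mem. Amer. Math. Soc.* 208, 2010.

[23] A. A. Sherstov. The pattern matrix method. *SIAM J. Comput.* 40, 2011.

[24] A. A. Sherstov. Strong direct product theorems for quantum communication and query complexity. arXiv:1011.4935, 2010.

[25] A. A. Sherstov. Making polynomials robust to noise. *Theory of Computing* 9, 2013.

[26] Y. Shi and Y. Zhu. Quantum communication complexity of block-composed functions. *Quantum Inf. Comput.* 9, 2009.

[27] F. B. Weissler. Logarithmic Sobolev inequalities and hypercontractive estimates on the circle. *J. Funct. Anal.* 37, 1980.
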